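\documentclass[11pt]{article}
\usepackage[left=3cm,top=2.5cm,right=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\newtheorem*{conjecture}{Conjecture}

\title{Determining a Riemannian Metric from Least Areas:\\ All Dimensions, and a Sharp Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

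\begin{abstract}
We prove that a compact Riemannian manifold of dimension $n\ge3$ which is foliated by minimal hypersurfaces is determined by the areas of the leaves and of their minimal perturbations. All the hypersurfaces end on the boundary, and the metric is not assumed known anywhere. For smooth metrics this establishes a conjecture of Alexakis, Balehowsky and Nachman in its original boundary form, and in every dimension.

We then dispense with the foliation. A 3-manifold bounded by a strictly mean convex sphere is determined by the areas of its least-area discs \emph{if and only if} the uniquely minimizing discs fill a dense set. The same criterion holds for area-minimizing hypersurfaces in dimensions $3\le n\le7$, in strictly mean convex manifolds that contain no closed minimal hypersurface.

The proofs combine the Calder\'on problem on each minimizer with a gluing argument for local isometries. For $n\ge4$ they use the recently announced solution of the smooth anisotropic Calder\'on problem.
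\end{abstract}

\tableofcontents

\section{Introduction}

Boundary rigidity is the problem of recovering a compact Riemannian manifold from the distances between its boundary points. Some hypothesis is needed, because minimizing geodesics may avoid part of the interior. Michel \cite{Michel} conjectured that simplicity is enough. This is known in dimension two \cite{PU}, and in higher dimensions there is a positive result under a convex foliation condition \cite{SUV}.

Alexakis, Balehowsky and Nachman \cite{ABN} replaced lengths of geodesics by areas of minimizing surfaces. Their problem also arises in holography, where such areas compute entanglement entropies \cite{RT}; see \cite{BCFK} for a physical argument for reconstruction. We consider it in the following form.

\begin{question}
Which Riemannian manifolds are determined by the least areas of the hypersurfaces that span closed hypersurfaces of the boundary?
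\end{question}

The main theorem of \cite{ABN} gives uniqueness for mean convex 3-balls which are foliated by area-minimizing discs and are either close to Euclidean or sufficiently thin or straight. The boundary metric is assumed known. The authors expected the foliation alone to suffice.

\begin{conjecture}[\cite{ABN}]
If a Riemannian 3-ball is foliated by properly embedded area-minimizing surfaces, then the areas of the leaves and of all nearby perturbed leaves determine the metric, up to an isometry fixing the boundary.
\end{conjecture}

The closest later work is by C\^arstea, Lassas, Liimatainen and Tzou \cite{CLLT}, building on \cite{CLLT0,CLT}. They prove the conjecture in an \emph{exterior} formulation, for 3-manifolds and leaves of any topology. There the metric is known on an outer collar, the surfaces end inside that collar, and their portions in the collar are known. Without a foliation they obtain rigidity of Einstein metrics, from data that include non-minimizing surfaces. In general dimension, Busch, Liimatainen, Salo and Tzou \cite{BLST} recover small conformal perturbations of an analytic metric, with stability. Alvarez, Lefeuvre, Lowe and Smith \cite{ALLS} treat a class of metrics on the 3-ball using only a three-parameter family of boundary circles. The last two works use far fewer measurements than we do.

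Throughout, manifolds and metrics are $C^\infty$. We compare two compact, connected, oriented Riemannian manifolds $(M_1,g_1)$ and $(M_2,g_2)$ of dimension $n\ge3$ with the same nonempty oriented boundary $N$. We do not assume that they are diffeomorphic, or that $g_1$ and $g_2$ agree on $N$. A compact hypersurface $Y$ is \emph{properly embedded} if it is embedded, transverse to $N$, and $\partial Y=Y\cap N$.

\begin{defn}
Let $P\subset N$ be closed and nowhere dense in $N$. A \textbf{minimal foliation} of $(M,g)$ with poles $P$ is a proper submersion $\tau$ of $M\setminus P$ onto an open interval, whose level sets $Y(t)$ are connected, properly embedded minimal hypersurfaces with nonempty boundary.
\end{defn}

In \cite{ABN} the poles are two points. The leaves of a minimal foliation are strictly stable. Hence every hypersurface of $N$ near $\partial Y(t)$ bounds a unique minimal hypersurface near $Y(t)$, which we call a \emph{perturbed leaf}.

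\begin{theorem}\label{thm:fol}
Let $n\ge3$. Let $\tau_1,\tau_2$ be minimal foliations of $(M_1,g_1)$ and $(M_2,g_2)$ with the same poles $P$, and with $\tau_1=\tau_2$ on $N\setminus P$. Suppose that for every $t$, and every hypersurface of $N$ sufficiently close to $\partial Y_1(t)=\partial Y_2(t)$, the two perturbed leaves have the same area. Then there is an isometry $(M_1,g_1)\to(M_2,g_2)$ which is the identity on $N$.
\end{theorem}

A perturbed leaf is the only properly embedded minimal hypersurface with its boundary. Indeed, the maximum principle confines any other one between two leaves close to $Y(t)$, and a second application, to the perturbed foliation, identifies it. So Theorem \ref{thm:fol} contains the conjecture, and the main theorem of \cite{ABN}, for smooth metrics.

A foliation is not necessary for uniqueness. To state what is necessary, we consider two standard versions of the least-area problem.

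\begin{defn}\label{def:shadow}
Let $N=\partial M$ be strictly mean convex. We define the \textbf{least area function} $\A$ in two settings.
\begin{itemize}
\item[{\rm(D)}] $n=3$ and $N$ is a sphere. For a smooth closed disc $\Omega\subset N$, $\A(\Omega)$ is the least area of a disc in $M$ with boundary $\partial\Omega$.
\item[{\rm(H)}] $3\le n\le7$. For a smooth compact domain $\Omega\subset N$ with $\partial\Omega\ne\emptyset$, $\A(\Omega)$ is the least area of a hypersurface in $M$ which, together with $\Omega$, bounds a region.
\end{itemize}
Call a minimizer \textbf{unique} if it is the only one for its domain $\Omega$. The \textbf{shadow} of $(M,g)$ is the complement of the closure of the union of the unique minimizers.

We say that $(M_1,g_1)$ is \textbf{least-area rigid} if every $(M_2,g_2)$ with strictly mean convex boundary $N$ and $\A_2=\A_1$ is isometric to it, by a map which is the identity on $N$.
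\end{defn}

Setting (D) is that of \cite{ABN}, and (H) is that of \cite{RT}. The word ``shadow'' is borrowed from holography \cite{Shadows}. In setting (D) we answer the Question completely.

\begin{theorem}\label{thm:disc}
Let $(M_1,g_1)$ be a 3-manifold bounded by a strictly mean convex sphere, and consider least-area discs.
\begin{enumerate}
\item If $(M_2,g_2)$ is another such manifold and $\A_1=\A_2$, then there is an isometry $V_1\to V_2$ which is the identity on $N$. Here $V_j\supset N$ is open in $M_j$ and is a dense subset of the complement of the shadow.
\item $(M_1,g_1)$ is least-area rigid if and only if its shadow is empty.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:hyp}
Let $3\le n\le7$. Suppose that $(M_1,g_1)$ has strictly mean convex boundary and contains no closed embedded minimal hypersurface. Then, in setting {\rm(H)}, it is least-area rigid if and only if its shadow is empty.
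\end{theorem}

\begin{remark}
Shadows occur. In setting (D) every minimizer has area at most $|N|$. If $M$ contains a Euclidean ball of radius $2R$ with $\pi R^2>|N|$, the monotonicity formula puts the concentric open ball of radius $R$ in the shadow.

There are also balls with no shadow and no minimal foliation. Take $g=dr^2+b(r)^2g_{S^2}$ for $r\le2$, where $b$ is a $C^0$-small modification of $\sinh r$ near $r=1$ with $b'(1)=0$. The sphere $r=1$ is minimal, so the maximum principle rules out a minimal foliation. On the other hand $I(r)=\int_0^rb$ satisfies $2I<b^2$ for $r>0$. In spherical coordinates the exact form $d(I\sin^2\theta\,d\varphi)$ has squared norm
\[
\sin^2\theta+(2I/b^2)^2\cos^2\theta\le1 .
\]
It calibrates the equatorial disc, and its norm is less than one off that disc. So all equatorial discs are unique minimizers, and Theorem \ref{thm:disc} shows that $g$ is least-area rigid.
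\end{remark}

\begin{remark}
The external input in all three theorems is uniqueness for the Calder\'on problem in dimension $n-1$. For discs this is classical \cite{Sylvester,Nachman}, so Theorem \ref{thm:disc} and the conjecture for disc leaves rest only on published results. For other surfaces we use \cite{CLT}, and for $n\ge4$ we use the preprint \cite{OAI}. The precise statements are in Section \ref{app:cal}.

We do not treat the $C^4$ metrics allowed in \cite{ABN}. We also leave open whether Theorem \ref{thm:hyp} holds in the presence of closed minimal hypersurfaces, or for $n\ge8$, where minimizers can be singular.
\end{remark}

\subsection{Outline of the main ideas.}

As in \cite{ABN}, we start from the second variation of area. A particular combination of second variations equals the Dirichlet energy of a conductivity on the hypersurface, with no boundary terms. This is why no knowledge of the metric near $N$ is needed. The Calder\'on problem then matches each minimal hypersurface of $M_1$ with the corresponding one of $M_2$.

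The main local step is to show that these matchings are restrictions of a single map. We follow the image of a point while the hypersurface is tilted about it. Tilts were introduced in \cite{ABN}, and Sun and Uhlmann \cite{SunU} remove the dependence of a gauge on the point of linearization in a similar spirit. Here the motion of the image is described by a symmetric tensor $B$. It vanishes for algebraic reasons if $n\ge4$, and by a Cauchy--Riemann equation if $n=3$. The result is an isometry between full neighbourhoods of any two strictly stable minimal hypersurfaces with the same area data (Proposition \ref{prop:local}).

Without a foliation there are two more difficulties. First, we must recognize from $\A$ alone which minimizers are unique and strictly stable. Second, we must glue isometries that are defined on neighbourhoods of uncontrolled size, whose union is only dense. For this we view local isometries as horizontal sections of a connection and estimate its curvature.

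\medskip
\textbf{Outline of the paper:} Section 2 passes from areas to conductivities and constructs the matching maps. Section 3 derives and solves the equations for their variation. Section 4 contains the proofs of the three theorems. Three auxiliary results are proved in the Appendix.

\medskip
\textbf{Notation:} We put $m=n-1$, write $|Y|$ for area and $d_N$ for the distance to $N$, and sum over repeated indices. We often use two elementary facts. Two local isometries on a connected open set coincide if their 1-jets agree at one point. A local isometry that fixes an open piece of $N$ is the identity in boundary normal coordinates near that piece.

\section{Minimal Graphs and Their Conductivities}

\subsection{Area Data Yield an Energy Form}

Let $\gamma\subset N$ be a closed hypersurface with a fixed collar $\gamma\times(-1,1)\subset N$, and let $t$ be the collar coordinate. Write $\gamma_f$ for the graph of $f\in C^\infty(\gamma)$. We call $f$ \emph{small} if it lies in a sufficiently small convex neighbourhood of zero in $C^\infty(\gamma)$.

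We say that $Y\subset M$ \emph{spans} $\gamma$ if it is a properly embedded minimal hypersurface with $\partial Y=\gamma$, has no closed components, and is cooriented so that $\partial_t$ points to its positive side. Identify a neighbourhood of $Y$ with $Y\times(-\epsilon,\epsilon)$, extending the given collar. The graph of $u:Y\to(-\epsilon,\epsilon)$ has area $\int_Ya(y,u,du)$, where $a$ is the density
\begin{equation}\label{eq:a}
a(y,t,p)=|dt-p|_G,\qquad G=(\det g)\,g^{-1},\qquad p\in T_y^*Y .
\end{equation}
Thus $a^2$ is a quadratic polynomial in $p$, and $a_{pp}$ is positive definite. The second variation at a minimal graph is
\[
Q(v,v')=\int_Y a_{pp}(dv,dv')+a_{pt}\cdot d(vv')+a_{tt}\,vv' .
\]
A Jacobi field is a function $v$ with $Q(v,v')=0$ whenever $v'|_\gamma=0$. In that case $Q(v,v')$ depends on $v'$ only through $v'|_\gamma$. Expanding both sides shows that for any functions $\psi,w,w'$,
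\begin{equation}\label{eq:ground}
Q(\psi w,\psi w')-Q(\psi,\psi ww')=\int_Y\psi^2a_{pp}(dw,dw').
\end{equation}
We call $Y$ \emph{strictly stable} if $Q(v,v)>0$ for all nonzero $v$ vanishing on $\gamma$. By \eqref{eq:ground}, this holds if there is a Jacobi field which is positive on all of $Y$.

Suppose that $Y$ is strictly stable. For small $f$ the implicit function theorem gives a unique small minimal graph $u_f$ with boundary value $f$. It is strictly stable, and $u_f(y)$ is jointly smooth when $f$ varies in a finite-dimensional family. Denote this graph by $Y(f)$ and its area by $S(f)$.

Let $\partial_\phi$ denote differentiation with respect to $f$ in the direction $\phi\in C^\infty(\gamma)$, and $\partial_{\mathbf 1}$ the case $\phi\equiv1$. Then $\partial_\phi u_f$ is the Jacobi field with boundary value $\phi$. By the maximum principle $\psi_f=\partial_{\mathbf 1}u_f$ is positive, so the hypersurfaces $Y(f+s)$, for small constants $s$, foliate a neighbourhood of $Y(f)$. Define
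\begin{equation}\label{eq:sigma}
\sigma_f=\psi_f^2\,a_{pp}(y,u_f,du_f),\qquad w_{f,\phi}=\frac{\partial_\phi u_f}{\partial_{\mathbf 1}u_f}.
\end{equation}
Regarded as objects on $Y(f)$, these do not depend on the product coordinates. Indeed $w_{f,\phi}$ is a ratio of two normal speeds. Also $\sigma_f=\ell^2h^{-1}dV_h$, where $h$ is the induced metric and $\ell$ is the normal speed of $s\mapsto Y(f+s)$.

A \emph{conductivity} is a positive definite, symmetric, contravariant 2-tensor density $\sigma$. A function $w$ is \emph{$\sigma$-harmonic} if $\partial_i(\sigma^{ij}\partial_jw)=0$. The \emph{energy form} of $\sigma$ sends $\phi\in C^\infty(\gamma)$ to $\int\sigma(dw,dw)$, where $w$ is the $\sigma$-harmonic extension of $\phi$.

\begin{lemma}\label{lem:energy}
The function $w_{f,\phi}$ is the $\sigma_f$-harmonic extension of $\phi$. The energy form of $\sigma_f$ is
\[
\phi\longmapsto D^2S_f(\phi,\phi)-D^2S_f(1,\phi^2).
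\]
\end{lemma}

\begin{proof}
Put $w=w_{f,\phi}$ and $\psi=\psi_f$, so that $\psi$ and $\psi w$ are Jacobi fields. If $w'|_\gamma=0$, the left side of \eqref{eq:ground} vanishes. Hence $w$ is $\sigma_f$-harmonic.

The function $\partial_\phi\partial_\chi u_f$ vanishes on $\gamma$, so it does not contribute to the first variation of area. Therefore $D^2S_f(\phi,\chi)=Q(\partial_\phi u_f,\partial_\chi u_f)$. Since $\psi w^2$ has boundary value $\phi^2$, it follows that $D^2S_f(1,\phi^2)=Q(\psi,\psi w^2)$. Now use \eqref{eq:ground} with $w'=w$.
\end{proof}

\subsection{Matching the Hypersurfaces}

The next statement is deduced from the literature in Section \ref{app:cal}.

\begin{prop}\label{prop:cal}
Let $Y_1,Y_2$ be compact oriented manifolds of dimension $m\ge2$, without closed components and with the same oriented boundary $\gamma$. Suppose that smooth conductivities $\sigma_1,\sigma_2$ on them have the same energy form. Then there is a diffeomorphism $\Phi:Y_1\to Y_2$, equal to the identity on $\gamma$, with $\Phi^*\sigma_2=\sigma_1$.
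\end{prop}

We also need a supply of harmonic functions. The following duality argument is standard; compare the Poisson embedding of \cite{LLS}.

\begin{lemma}\label{lem:jets}
Let $\sigma$ be a conductivity on a manifold $Y$ as in Proposition \ref{prop:cal}, and consider $\sigma$-harmonic functions that are smooth up to the boundary.
\begin{enumerate}
\item They separate the points of $Y$, and their differentials fill $T_y^*Y$ at every $y\in Y$. Hence finitely many of them embed $Y$ in a Euclidean space.
\item If $y$ is an interior point and $H$ is a symmetric matrix with $\sigma^{ij}(y)H_{ij}=0$, then one of them has zero differential and Hessian $H$ at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=\partial_i\sigma^{ij}\partial_j$. Suppose that a distribution $T$, supported at finitely many interior points, annihilates all harmonic functions. Solve $LU=T$ with $U|_\gamma=0$. By Green's formula the normal derivative of $U$ vanishes on $\gamma$. By unique continuation, $U$ is supported at the same points as $T$. Applying $L$ raises the order of such a distribution by exactly two.

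Thus $T=0$ if its order is at most one. If $T$ has order two and is supported at $y$, it is a multiple of $w\mapsto Lw(y)$. By duality this proves the second claim, and the first claim for interior points.

For $y\in\gamma$, choose boundary data with a strict global maximum at $y$. The extension separates $y$ from all other points, and by Hopf's lemma its differential at $y$ is a nonzero conormal. Tangential derivatives can be prescribed freely. The embedding follows by compactness.
\end{proof}

From here to the end of Section 3 we make the following assumption.
\begin{itemize}
\item[$(*)$] The hypersurfaces $Y_j\subset M_j$, $j=1,2$, span $\gamma$ and are strictly stable, and $S_1(f)-S_2(f)$ is constant for small $f$.
\end{itemize}

\begin{lemma}\label{lem:match}
For each small $f$ there is a unique diffeomorphism $\Phi_f:Y_1(f)\to Y_2(f)$ which is the identity on $\gamma_f$ and satisfies $\Phi_f^*\sigma_{2,f}=\sigma_{1,f}$. It depends smoothly on $f$ in finite-dimensional families, and
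\begin{equation}\label{eq:match}
w_{1,f,\phi}=w_{2,f,\phi}\circ\Phi_f\qquad\text{for all }\phi\in C^\infty(\gamma).
\end{equation}
\end{lemma}

\begin{proof}
Existence follows from Lemma \ref{lem:energy} and Proposition \ref{prop:cal}. The two sides of \eqref{eq:match} solve the same Dirichlet problem, so they are equal.

Given $f_0$, choose $\phi_1,\dots,\phi_k$ so that $W_{2,f}=(w_{2,f,\phi_i})_{i\le k}$ is an embedding for $f=f_0$. It remains one for nearby $f$. Define $W_{1,f}$ in the same way. Then $\Phi_f=W_{2,f}^{-1}\circ W_{1,f}$, which gives uniqueness and smoothness.
\end{proof}

\section{Equations for the Matching Maps}

Fix a small $\epsilon>0$. For small $f$ define a diffeomorphism
\[
F_f:\bigcup_{|s|<\epsilon}Y_1(f+s)\longrightarrow\bigcup_{|s|<\epsilon}Y_2(f+s),\qquad F_f=\Phi_{f+s}\ \text{ on }Y_1(f+s).
\]
It is the identity on the part of $N$ in its domain. For all sufficiently small $f$ the domain contains a fixed neighbourhood $O$ of $Y_1$. Our aim is to show that $\partial_\phi F_f=0$.

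Fix $f$ and put $Y=Y_1$. Parametrize the domain of $F_f$ by $(y,t)\mapsto(y,u_{1,f+t}(y))$, and transfer these coordinates to $M_2$ by $F_f$. Both metrics then live on $Y\times(-\epsilon,\epsilon)$. On the boundary the new coordinate is the old one minus $f$, so we may rename $f$ as $0$. We regard the maps $\Phi$ as maps of $Y$, by projecting the graphs. For constant boundary values $t$, and $j=1,2$, we now have
\begin{equation}\label{eq:gauge}
u_{j,t}\equiv t,\qquad \psi_{j,t}\equiv1,\qquad \Phi_t=\mathrm{id},\qquad (a_j)_{pp}(y,t,0)=\sigma_t ,
\end{equation}
where $\sigma_t=\sigma_{1,t}=\sigma_{2,t}$. By Lemma \ref{lem:energy}, the Jacobi field $\partial_\phi u_{j,t}$ is the $\sigma_t$-harmonic extension of $\phi$. It is therefore the same for both metrics, and we denote it by $v_\phi(y,t)$.

On the leaf with parameter $t$, let
\[
X_\phi=\frac{d}{ds}\Big|_{s=0}\Phi_{t+s\phi}.
\]
This vector field vanishes on $\gamma$. Differentiating the relation
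\[
F_{s\phi}\big(y,u_{1,t+s\phi}(y)\big)=\big(\Phi_{t+s\phi}(y),\,u_{2,t+s\phi}(\Phi_{t+s\phi}(y))\big)
\]
at $s=0$ gives
\begin{equation}\label{eq:dF}
\partial_\phi F=(X_\phi,0).
\end{equation}
Below $t$ is fixed, $\sigma=\sigma_t$, and $d$ is the differential on $Y$.

\begin{lemma}\label{lem:B}
There is a smooth symmetric contravariant 2-tensor $B$ on $Y$, vanishing on $\gamma$, such that $X_\phi=B\,dv_\phi$ for all $\phi$. There is also a vector field $c$ such that every $\sigma$-harmonic function $v$ satisfies
\begin{equation}\label{eq:Lie}
(\mathcal L_{B\,dv}\,\sigma)^{ij}=\big(c^i\sigma^{jk}+c^j\sigma^{ik}+c^k\sigma^{ij}\big)\partial_kv .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:sigma} and \eqref{eq:gauge}, at $f=t$ we have
\[
\partial_\phi\psi_{j,f}=\partial_tv_\phi,\qquad \partial_\phi w_{j,f,\chi}=\partial_\phi\partial_\chi u_{j,f}-v_\chi\,\partial_tv_\phi .
\]
The term $\partial_tv_\phi$ does not depend on $j$. So differentiating \eqref{eq:match} gives
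\[
dv_\chi(X_\phi)=\partial_\phi\partial_\chi(u_{1,f}-u_{2,f}),
\]
which is symmetric in $\phi$ and $\chi$.

Near any point of $Y$, Lemma \ref{lem:jets} provides $\chi_1,\dots,\chi_m$ for which the $dv_{\chi_i}$ form a coframe. The identities $dv_{\chi_i}(X_\phi)=dv_\phi(X_{\chi_i})$ show that $X_\phi=B\,dv_\phi$ for a smooth tensor $B$. It is unique, symmetric and zero on $\gamma$.

Next differentiate $\Phi_f^*\sigma_{2,f}=\sigma_{1,f}$ to get $\mathcal L_{X_\phi}\sigma=\partial_\phi(\sigma_{1,f}-\sigma_{2,f})$. By \eqref{eq:sigma} and \eqref{eq:gauge},
\[
\partial_\phi\sigma_{j,f}=2(\partial_tv_\phi)\,\sigma+v_\phi\,\partial_t\sigma_t+(a_j)_{ppp}(y,t,0)\cdot dv_\phi .
\]
The first two terms cancel in the difference. Since $a^2$ is quadratic in $p$, its third derivatives vanish, that is,
\[
a\,a_{p_ip_jp_k}=-\big(a_{p_i}a_{p_jp_k}+a_{p_j}a_{p_ip_k}+a_{p_k}a_{p_ip_j}\big).
\]
This gives \eqref{eq:Lie}, with $c=(a_2)_p/a_2-(a_1)_p/a_1$ evaluated at $p=0$.
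\end{proof}

\begin{lemma}\label{lem:B0}
$B=0$.
\end{lemma}

\begin{proof}
Because $\sigma$ is a density,
\[
(\mathcal L_X\sigma)^{ij}=\partial_k(X^k\sigma^{ij})-\sigma^{kj}\partial_kX^i-\sigma^{ik}\partial_kX^j .
\]
At an interior point $y$ choose coordinates in which $\sigma(y)$ is a multiple of the identity. Let $H$ be symmetric and trace-free. By Lemma \ref{lem:jets} there is a harmonic $v$ with $dv(y)=0$ and Hessian $H$. For this $v$, equation \eqref{eq:Lie} at $y$ reads
\begin{equation}\label{eq:alg}
\tr(BH)\,I=BH+HB .
\end{equation}

Suppose $m\ge3$. Taking traces gives $(m-2)\tr(BH)=0$ for all such $H$, so $B=bI$. Then \eqref{eq:alg} gives $b=0$.

Suppose $m=2$. Write $B=bI+B_0$ with $B_0$ trace-free. The matrix $B_0$ satisfies \eqref{eq:alg} identically, so again $b=0$. Choose an isothermal coordinate $z$, in which $\sigma^{ij}=\kappa\delta^{ij}$. The function $\kappa=(\det\sigma)^{1/2}$ is globally defined. In complex components,
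\[
\sigma^{zz}=0,\qquad\sigma^{z\bar z}=2\kappa,\qquad B^{z\bar z}=0,\qquad (B\,dv)^z=\beta v_z,\quad\text{where }\beta=B^{zz}.
\]
The $zz$ component of \eqref{eq:Lie} is $-\partial_{\bar z}(\beta v_z)=c^zv_{\bar z}$. The equation for $v$ is $2\kappa v_{z\bar z}=-\kappa_zv_{\bar z}-\kappa_{\bar z}v_z$. Together they give
\[
\Big(\beta_{\bar z}-\frac{\kappa_{\bar z}}{2\kappa}\beta\Big)v_z+\Big(c^z-\frac{\kappa_z}{2\kappa}\beta\Big)v_{\bar z}=0 .
\]
At each point $v_z$ is an arbitrary complex number, so both coefficients vanish. Hence $\kappa^{-1/2}\beta\,\partial_z\otimes\partial_z$ is holomorphic. It vanishes on $\gamma$, and every component of $Y$ meets $\gamma$. So it vanishes identically.
\end{proof}

\begin{prop}\label{prop:local}
Assume $(*)$. Then there is an isometry $F$ from a neighbourhood of $Y_1$ in $M_1$ onto a neighbourhood of $Y_2$ in $M_2$. It is the identity on $N$ where defined, and it maps $Y_1(f)$ onto $Y_2(f)$ for all small $f$.
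\end{prop}

\begin{proof}
By \eqref{eq:dF} and Lemmas \ref{lem:B} and \ref{lem:B0}, $\partial_\phi F_f=0$ for every small $f$ and every $\phi$. So on $O$ all the maps $F_f$ equal $F:=F_0$. In particular $\Phi_f$ is the restriction of $F$ to $Y_1(f)$.

Use $F$ to put both metrics in the same product coordinates. Then $u_{1,f}=u_{2,f}=:u_f$ and $\sigma_{1,f}=\sigma_{2,f}$ for all small $f$. By \eqref{eq:sigma},
\[
(a_1)_{pp}=(a_2)_{pp}\quad\text{at all points }(y,u_f(y),du_f(y)).
\]
For fixed $y$, the map $f\mapsto(u_f(y),du_f(y))$ has surjective derivative. This follows from $\partial_\phi u_f=\psi_fw_{f,\phi}$ and Lemma \ref{lem:jets}, since constants are harmonic. Hence, at each point near $Y_1$, the function $a_1-a_2$ is affine on a nonempty open set of covectors $p$.

By \eqref{eq:a}, this says that $|\xi|_{G_1}-|\xi|_{G_2}$ agrees with a linear function on an open cone of ambient covectors $\xi$. By analyticity it does so for all $\xi\ne0$. Since it is even in $\xi$, it vanishes. Thus $G_1=G_2$. Finally $\det G=(\det g)^{n-1}$, so $g_1=g_2$.
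\end{proof}

\section{Proofs of the Main Theorems}

\subsection{Proof of Theorem \ref{thm:fol}}

The normal speed $1/|\nabla\tau_j|$ is a positive Jacobi field on each leaf, so the leaves are strictly stable. Fix $t$ and take $\tau_j-t$ as collar coordinate for $\partial Y_j(t)$ in $N$. Proposition \ref{prop:local} gives an interval $I_t\ni t$ and an isometry $\tau_1^{-1}(I_t)\to\tau_2^{-1}(I_t)$ which fixes $N$ and maps $Y_1(t')$ onto $Y_2(t')$.

Any nonempty overlap of two such domains is connected and meets $N$, so the isometries agree on it. They combine into a bijective isometry $F:M_1\setminus P\to M_2\setminus P$.

Since $N\setminus P$ is dense in $N$, the two metrics induce the same metric on $N$. In boundary normal coordinates $F$ is the identity over $N\setminus P$, and hence, by continuity, on a whole collar. So it extends smoothly across $P$. \qed

\subsection{Regular Domains}

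We now work in setting (D) or (H). We use the following standard properties of minimizers in a strictly mean convex manifold. For (D) see \cite{MY1,MY2,Schoen,White87}, and for (H) see \cite{Simon,Allard,HS}.
\begin{itemize}
\item[(F1)] Minimizers exist. They are smooth, properly embedded, stable minimal hypersurfaces.
\item[(F2)] If $\Omega_k\to\Omega$ smoothly, any sequence of minimizers for $\Omega_k$ has a subsequence converging smoothly to a minimizer for $\Omega$. In particular $\A$ is continuous.
\item[(F3)] In (D), distinct minimizers for $\Omega$ meet only along $\partial\Omega$. In (H), if two minimizers for $\Omega$ cut off regions $E$ and $E'$, then $E\cap E'$ is also cut off by a minimizer.
\item[(F4)] On each compact subset of the interior of $M$, the second fundamental forms of all minimizers, and each of their derivatives, are uniformly bounded.
\end{itemize}

In (H) a minimizer in $M_2$ might have closed components. We call the union of the other components its \emph{anchored part}. In (D), and for $M_1$ in Theorem \ref{thm:hyp}, this is the whole minimizer.

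A domain $\Omega$ is \emph{regular} if all its minimizers have the same anchored part $Y_\Omega$, and $Y_\Omega$ is strictly stable. Fix a collar of $\gamma=\partial\Omega$ with $t$ increasing out of $\Omega$, and let $\Omega_f$ be the nearby domain bounded by $\gamma_f$. The next lemma refines the observation in \cite{ABN} that gaps between minimizers are detected by the differentiability of the area.

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item If $\Omega$ is regular, then for small $f$ the domain $\Omega_f$ is regular, $Y_{\Omega_f}=Y_\Omega(f)$, and $\A(\Omega_f)-S(f)$ is constant.
\item $\Omega$ is regular if and only if there are constants $b,\Lambda$ such that
\begin{equation}\label{eq:support}
\A(\Omega_t)\ge\A(\Omega)+bt-\Lambda t^2\qquad\text{for all small }t\in\RR .
\end{equation}
\item For every $\Omega$ there are arbitrarily small constants $t$ for which $\Omega_t$ is regular.
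\end{enumerate}
\end{lemma}

\begin{proof}
1. By (F2), the anchored part of a minimizer for $\Omega_f$ is a small graph over $Y_\Omega$. So it equals $Y_\Omega(f)$. Let $Z$ and $Z'$ be the closed parts of minimizers for $\Omega$ and $\Omega_f$. Then $Y_\Omega(f)\cup Z$ is a competitor for $\Omega_f$, and $Y_\Omega\cup Z'$ is a competitor for $\Omega$. Hence $|Z|=|Z'|$.

2. If $\Omega$ is regular, then $\A(\Omega_t)$ is smooth in $t$ by part 1, and \eqref{eq:support} holds.

Conversely, assume \eqref{eq:support}, and let $Y$ be the anchored part of any minimizer. For $v\in C^\infty(Y)$ with $v|_\gamma=1$, the graph of $tv$ provides a competitor for $\Omega_t$. Therefore
\[
\A(\Omega_t)\le\A(\Omega)+b_Yt+\tfrac12Q(v,v)t^2+o(t^2),\qquad b_Y=\int_\gamma|\partial_t^\perp|\cos\theta_Y .
\]
Here $\partial_t^\perp$ is the component of $\partial_t$ normal to $\gamma$, and $\theta_Y\in(0,\pi)$ is the angle between $Y$ and $\Omega$. Comparison with \eqref{eq:support} gives $b_Y=b$ and $Q(v,v)\ge-2\Lambda$.

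If $Y$ were not strictly stable, it would carry a nonzero Jacobi field $v_0\ge0$ vanishing on $\gamma$. Integration by parts and Hopf's lemma give $Q(1,v_0)\ne0$. Then
\[
Q(1+\lambda v_0,1+\lambda v_0)=Q(1,1)+2\lambda Q(1,v_0)
\]
is unbounded below, a contradiction.

For uniqueness, (F3) reduces us to two anchored parts $Y,Y'$, one of which lies weakly on one side of the other near $\gamma$. Then, say, $\theta_Y\le\theta_{Y'}$ everywhere. Since $b_Y=b_{Y'}$, the angles are equal. By Hopf's lemma $Y$ and $Y'$ coincide near $\gamma$, and by unique continuation $Y=Y'$.

3. Minimize the continuous function $\A(\Omega_t)+\Lambda t^2$ over a closed interval about $0$. The minimum points tend to $0$ as $\Lambda\to\infty$. At each interior one, part 2 applies.
\end{proof}

Let $V\subset M$ be the union of the hypersurfaces $Y_\Omega$ over all regular $\Omega$. It is open, by part 1. It contains $N$, by Lemma \ref{lem:cap} in the Appendix. Suppose that minimizers have no closed components. Then each $Y_\Omega$ is a unique minimizer, and by part 3 and (F2) every unique minimizer is a limit of these. So \emph{the shadow is $M\setminus\overline V$}.

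\begin{proof}[Proof of the ``only if'' statements in Theorems \ref{thm:disc} and \ref{thm:hyp}]
Suppose that the shadow of $M_1$ is not empty. Take a nonzero smooth function $\chi\ge0$ with compact support in it, and put $g_2=(1+\chi)g_1$. The metrics agree near $N$, and $\A_2\ge\A_1$. If $\Omega$ is regular for $g_1$, its minimizer misses the support of $\chi$, so $\A_2(\Omega)=\A_1(\Omega)$. By density and continuity $\A_2=\A_1$. But $g_2$ has larger volume than $g_1$, so the two are not isometric.
\end{proof}

From now on assume that $\A_1=\A_2$. By part 2 of Lemma \ref{lem:reg}, the two manifolds have the same regular domains. By part 1, assumption $(*)$ holds for each of them. So each regular $\Omega$ yields an isometry $F_\Omega$, defined near $Y_\Omega\subset M_1$ and fixing $N$. Let $F_N$ be the map between collars of $N$ which is the identity in boundary normal coordinates.

\begin{lemma}\label{lem:collar}
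There is $\epsilon>0$ such that the collar $\{d_N<2\epsilon\}$ lies in $V_1$ and $F_N$ is an isometry on it. Moreover, every $F_\Omega$ agrees with $F_N$ near each point of $Y_\Omega\cap\{d_N<2\epsilon\}$.
\end{lemma}

\begin{proof}
Each $F_\Omega$ equals $F_N$ near $\partial\Omega$. Since $V_1$ is open and contains $N$, the first statement follows by compactness. Decrease $\epsilon$ so that the level sets of $d_N$ in the collar are strictly mean convex. By the maximum principle, $d_N$ has no positive local minimum on $Y_\Omega$ inside the collar. So every component of $Y_\Omega\cap\{d_N<2\epsilon\}$ reaches $N$, and the agreement propagates along it.
\end{proof}

\subsection{A Connection on the Space of 1-Jets}

We use the rolling construction that underlies the Cartan--Ambrose theorem. Embed $M_2$ isometrically in a closed Riemannian $n$-manifold $\widehat M_2$. Let $\QQ$ be the compact manifold of triples $(x,z,L)$, where $x\in M_1$, $z\in\widehat M_2$, and $L:T_xM_1\to T_z\widehat M_2$ is a linear isometry. Call a curve in $\QQ$ \emph{horizontal} if $\dot z=L\dot x$ and $L$ is parallel.

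This defines a connection on the fibre bundle $\pi:\QQ\to M_1$. Its horizontal sections are exactly the 1-jets $j^1F$ of local isometries. Let $\Theta$ be its curvature. It is a smooth tensor on $\QQ$, and it vanishes along every horizontal section over an open set. Fix a Riemannian metric on $\QQ$, and write $\xi^{\rm v}$ for the vertical part of a tangent vector $\xi$.

\begin{lemma}\label{lem:roll}
\begin{enumerate}
\item Let $q$ and $q'$ be lifts of a path of length at most $\ell$, with $q'$ horizontal. If they agree at one end, their distance at the other end is at most $C_\ell\int|\dot q^{\rm v}|$.
\item Let $q(s,\theta)$, $0\le\theta\le1$, be a lift of a map $c(s,\theta)$ whose $\theta$-curves have length at most one. Suppose that $\partial_\theta q$ is horizontal everywhere and that $\partial_sq$ is horizontal at $\theta=0$. Then
\[
|(\partial_sq)^{\rm v}(s,1)|\le C\int_0^1|\Theta(q)|\,|\partial_sc|\,|\partial_\theta c|\,d\theta .
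\]
\end{enumerate}
\end{lemma}

\begin{proof}
In a local trivialization with fibre coordinate $y$, horizontality reads $dy=\omega(x,y)\,dx$. By Gronwall's inequality, horizontal transport along paths of length at most $\ell$ is uniformly Lipschitz. Transporting all points of $q$ to a single fibre gives part 1. In part 2, the vertical part $e=\partial_sy-\omega\,\partial_sc$ satisfies
\[
\partial_\theta e=(\partial_y\omega\cdot e)\,\partial_\theta c+\Theta(\partial_sc,\partial_\theta c),\qquad e|_{\theta=0}=0 .
\]
Apply Gronwall's inequality again.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $F:M_1\to\widehat M_2$ be a local isometry which equals $F_N$ near $N$ and maps a dense set into $M_2$. Then $F$ is an isometry of $M_1$ onto $M_2$.
\end{lemma}

\begin{proof}
By continuity $F(M_1)\subset M_2$. Since $F$ is open at interior points, it maps the interior into the interior. So $F:M_1\to M_2$ is a covering map. Each point of $N$ has exactly one preimage, so there is one sheet.
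\end{proof}

\subsection{Proof of Theorem \ref{thm:disc}}

\subsubsection{The local isometries agree:}

Let $Y=Y_\Omega$ and $Y'=Y_{\Omega'}$ be regular discs in $M_1$. We claim that every component of $Y\cap Y'$ meets $N$. This is the exchange argument of Meeks and Yau \cite{MY1}.

We may assume that $Y\ne Y'$. Near an interior point, $Y\cap Y'$ consists of finitely many arcs through that point, and the discs are transverse except at isolated points \cite[Chapter 7]{CM}. A component that misses $N$ is therefore a finite graph without free ends, and it contains a Jordan curve. This curve bounds discs $D\subset Y$ and $D'\subset Y'$, say with $|D'|\le|D|$. Replacing $D$ by $D'$ gives a disc spanning $\partial\Omega$, of area at most $|Y|$, with a crease. Rounding the crease lowers the area, which is impossible. The claim follows.

The set where $j^1F_\Omega=j^1F_{\Omega'}$ is open and closed in $Y\cap Y'$, and it contains $Y\cap Y'\cap N$. By the claim it is all of $Y\cap Y'$. So we can define $F:V_1\to V_2$ by $F=F_\Omega$ on $Y_\Omega$.

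The discs $Y_{\Omega_t}$ foliate a neighbourhood of $Y_\Omega$, and $F_{\Omega_t}=F_\Omega$ near them. Hence $F=F_\Omega$ near $Y_\Omega$, and $F$ is a local isometry. Exchanging $M_1$ and $M_2$ produces its inverse. This proves part 1 of the theorem.

\subsubsection{Extension from a dense set:}

Suppose now that the shadow of $M_1$ is empty, so that $V_1$ is dense. Put $J=j^1F$, and let $T_{x,x'}$ be horizontal transport along the short geodesic from $x$ to $x'$.

\begin{lemma}\label{lem:strip}
There are $C,\delta_0>0$ with the following property. If $x,x'\in V_1\cap\{d_N>\epsilon\}$ and $\delta=\dist(x,x')\le\delta_0$, then
\[
\dist\big(J(x'),T_{x,x'}J(x)\big)\le C\delta^2 .
\]
\end{lemma}

\begin{proof}
Let $x\in Y$ and $x'\in Y'$, where $Y$ and $Y'$ are regular discs. All constants below are independent of $Y$ and $Y'$.

\emph{Step 1: a height function.} Let $\EE(y,\rho)=\exp_y(\rho\nu)$ be the normal exponential map of $Y$. By (F4) we can choose $0<r<\min(1,\epsilon/10)$ so that the following hold.
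\begin{itemize}
\item If $d_N(y)\ge\epsilon/2$ and $|\rho|<r$, then $\EE$ has a local inverse, with uniformly bounded derivatives, on the ball of radius $2r$ about $\EE(y,\rho)$.
\item Intrinsic balls of radius $2r$ in $Y'$, centred in $\{d_N\ge\epsilon/2\}$, are discs of uniformly bounded geometry.
\end{itemize}
On the domain of such an inverse, $\rho$ is the signed distance to a sheet of $Y$. Since $Y$ is minimal, $|\Delta\rho|\le C|\rho|$. Also $\nabla^2\rho(\nabla\rho,\cdot)=0$. Since $Y'$ is minimal, with unit normal $\nu'$ say, we obtain
\[
|\Delta_{Y'}\rho|=|\Delta\rho-\nabla^2\rho(\nu',\nu')|\le C\big(|\rho|+|\nabla^{Y'}\rho|\big).
\]
So $\rho|_{Y'}$ solves a linear elliptic equation with bounded coefficients. Harnack's inequality and the gradient estimate give
\begin{equation}\label{eq:harnack}
|\nabla^{Y'}\rho|\le C|\rho|/\lambda
\end{equation}
at the centre of any intrinsic ball of radius $\lambda\le r$ in which $\rho$ has no zero.

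\emph{Step 2: a path along which the discs stay close.} Write $x'=\EE(y_0,\rho_0)$, where $|\rho_0|\le\delta$ and $y_0$ is within distance $C\delta$ of $x$ in $Y$. Let $c$ be a shortest path in $Y'$ from $x'$ to $\{d_N=\epsilon\}$, parametrized by arclength. Its length is uniformly bounded, because $|Y'|\le|N|$ and intrinsic $r$-balls centred on $c$ have area bounded below.

Lift the path as $c(s)=\EE(y(s),\rho(s))$, continuing the local inverse along it. Stop at the first time $s_*$, if there is one, at which the closed intrinsic $r$-ball about $c(s_*)$ contains a zero of $\rho$. Until then \eqref{eq:harnack} gives $|\rho(s)|\le C\delta$. In particular the lift can be continued, if $\delta_0$ is small.

If we have stopped, replace the rest of $c$ by a shortest path in $Y'$ from $c(s_*)$ to the zero set of $\rho$. Consider the point of this segment at distance $\lambda$ from its end. There $|\rho|\le\lambda$, and the open $\lambda$-ball about the point contains no zero. Integrating \eqref{eq:harnack} from $c(s_*)$ gives $|\rho|\le C\delta\lambda^{-C}$ as well. These two bounds together show that, in all cases,
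\[
|\rho(s)|\le C\delta^\alpha\quad\text{along }c,
\]
for a uniform $\alpha>0$. The path has bounded length, and it ends either where $\rho=0$ or on $\{d_N=\epsilon\}$.

\emph{Step 3: transport across the strip.} Let $q(s,\theta)$ be the horizontal lift of $\theta\mapsto\EE(y(s),\theta\rho(s))$ starting at $J(y(s))$.

Consider $\Theta$ along the horizontal lift of a unit speed geodesic normal to $Y$, starting on the image of $J$. It vanishes for small values of the parameter, because $J$ is a horizontal section over a neighbourhood of $Y$. We have no control on the size of that neighbourhood. However, all derivatives of $\Theta$ along lifted unit speed geodesics are uniformly bounded, by compactness of $\QQ$. Taylor's theorem therefore gives
\[
|\Theta(q(s,\theta))|\le C_k|\rho(s)|^k\qquad\text{for every }k .
\]
Choose $k\ge2/\alpha$. By part 2 of Lemma \ref{lem:roll}, $|(\partial_sq)^{\rm v}(s,1)|\le C\delta^2$.

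At the end of the path we have $q(s,1)=J(c(s))$. This is clear if $\rho=0$ there. Otherwise the last normal segment lies in the collar, where $J$ is a horizontal section. Since $J\circ c$ is horizontal, part 1 of Lemma \ref{lem:roll} gives
\[
\dist\big(T_{y_0,x'}J(y_0),J(x')\big)\le C\delta^2 .
\]
Finally, $J$ is horizontal along $Y$, and transport around a loop of length $C\delta$ moves points by $O(\delta^2)$. So we may replace $y_0$ by $x$.
\end{proof}

By Lemma \ref{lem:strip}, $J$ is Lipschitz on $V_1\cap\{d_N>\epsilon\}$ for the distance of $M_1$. It is already smooth on the collar. So it extends continuously to $M_1$, and the estimate of the lemma persists. That estimate says that the extension is differentiable, with horizontal derivative, at each point of $\{d_N>\epsilon\}$. Hence it is the 1-jet of a local isometry $M_1\to\widehat M_2$. Lemma \ref{lem:cover} completes the proof of Theorem \ref{thm:disc}. \qed

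\subsection{Proof of Theorem \ref{thm:hyp}}

It remains to prove rigidity when $V_1$ is dense. In setting (H) the intersection of two minimizers need not reach $N$, so the exchange argument is not available. Instead we work inwards from the boundary. Let
\[
\JJ=\{j^1F_\Omega(x):\ \Omega\text{ regular},\ x\in Y_\Omega\}\subset\QQ .
\]
Then $\pi(\JJ)=V_1$ is dense, and $\Theta=0$ on $\JJ$.

Call an open set $O\subset M_1$ \emph{good} if there is a horizontal section over $O$ whose image contains $\JJ\cap\pi^{-1}(O)$. Such a section is unique, by density. So the union $U$ of all good sets is good; let $J$ be its section. By Lemma \ref{lem:collar}, $U$ contains a collar of $N$. By Lemma \ref{lem:cover}, it suffices to show that the compact set $K=M_1\setminus U$ is empty.

Suppose not. Lemma \ref{lem:barrier} in the Appendix gives a point $p\in K$ and a smooth function $\rho$ near $p$ such that
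\[
\rho(p)=0,\qquad d\rho(p)\ne0,\qquad\rho\le0\text{ on }K,\qquad\tr_\Pi\nabla^2\rho(p)>0\text{ for every hyperplane }\Pi\subset T_pM_1 .
\]
Choose coordinates $(x',x_n)$ on a small box centred at $p$, with $x_n=\rho$. The part $\{x_n>0\}$ of the box lies in $U$. Extend $J$ from this part to a smooth section $\widetilde J$ over the box, by horizontal transport along the $x_n$-lines.

Fix $\mu>0$ so small that, after shrinking the box, the function $\tilde\rho=x_n-\mu|x'|^2$ satisfies $\tr_\Pi\nabla^2\tilde\rho\ge c_0>0$ for all hyperplanes $\Pi$ over the box. For small $\eta>0$ put
\[
D=\{\tilde\rho>-\eta,\ x_n<\eta\},\qquad e=\sup_D|\Theta(\widetilde J)| .
\]
The set $D$ is a neighbourhood of $p$ of diameter $O(\sqrt\eta)$. The constants below do not depend on $\eta$.

The $x_n$-segment from a point of $D$ up to the level $x_n=\eta$ stays in $D$ and has length $O(\eta)$. Also $\widetilde J$ is horizontal where $x_n>0$. Part 2 of Lemma \ref{lem:roll} therefore gives
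\begin{equation}\label{eq:vert}
|(d\widetilde J)^{\rm v}|\le C\eta\,e\qquad\text{on }\{\tilde\rho>-\eta\}.
\end{equation}

Let $x\in D\cap Y_\Omega$, with $\Omega$ regular. Since $Y_\Omega$ is minimal, $\Delta_{Y_\Omega}\tilde\rho\ge c_0$. So there is a unit speed geodesic $c$ of $Y_\Omega$ from $x$ with $(\tilde\rho\circ c)'(0)\ge0$ and $(\tilde\rho\circ c)''(0)\ge c_0/m$. By (F4) the third derivative of $\tilde\rho\circ c$ is uniformly bounded. Hence
\[
\tilde\rho(c(s))\ge\tilde\rho(x)+\frac{c_0}{4m}s^2\qquad\text{for }0\le s\le s_0,
\]
with $s_0>0$ uniform. Thus $c$ stays in $\{\tilde\rho>-\eta\}$, and it enters $\{x_n>0\}$ within length $C\sqrt\eta$. There $j^1F_\Omega=J=\widetilde J$. By \eqref{eq:vert} and part 1 of Lemma \ref{lem:roll},
\begin{equation}\label{eq:close}
\dist\big(j^1F_\Omega(x),\widetilde J(x)\big)\le C\eta^{3/2}e .
\end{equation}

Since $\Theta$ is Lipschitz and vanishes on $\JJ$, it follows that $|\Theta(\widetilde J(x))|\le C\eta^{3/2}e$. Such points $x$ are dense in $D$, so $e\le C\eta^{3/2}e$. For small $\eta$ this forces $e=0$. Then \eqref{eq:vert} and \eqref{eq:close} say that $D$ is good, which contradicts $p\in K$. \qed

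\section{Appendix}

\subsection{Proof of Proposition \ref{prop:cal}}\label{app:cal}

We use the following results. All coefficients are smooth.
\begin{itemize}
\item[(C1)] \cite{Sylvester,Nachman} Two conductivities on a closed 2-disc with the same energy form differ by a diffeomorphism that fixes the boundary pointwise.
\item[(C2)] \cite[Theorem 1.1]{CLT} Let $(Y_j,h_j)$ be compact, connected, oriented Riemannian surfaces with a common boundary. Suppose that the Dirichlet problems for $-\Delta_{h_j}+q_j$ are well posed and have the same Dirichlet-to-Neumann map. Then there is a conformal diffeomorphism $\Phi:Y_1\to Y_2$, equal to the identity on the boundary, with $\Phi^*(q_2\,dV_{h_2})=q_1\,dV_{h_1}$.
\item[(C3)] \cite[Theorem 1.1]{OAI} Let $Z$ be a compact connected manifold of dimension at least three, and let $\Gamma$ be a nonempty proper open subset of $\partial Z$. Suppose that two Riemannian metrics on $Z$ give the same Dirichlet energy to the harmonic extension of each boundary value supported in $\Gamma$. Then they differ by a diffeomorphism of $Z$ that fixes $\Gamma$ pointwise.
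\end{itemize}

A boundary value has zero energy exactly when it is constant on the boundary of each component. So the components of $Y_1$ and $Y_2$ correspond, and we may assume that both are connected. If both are 2-discs, (C1) applies.

Let $m=2$. Write $\sigma_j=\kappa_jh_j^{-1}dV_{h_j}$, choosing the conformal factors so that $h_1$ and $h_2$ induce the same arclength on $\gamma$. Put $q_j=\kappa_j^{-1/2}\Delta_{h_j}\kappa_j^{1/2}$, and let $\Lambda_j$ be the Dirichlet-to-Neumann map of $-\Delta_{h_j}+q_j$. The operator associated with the energy form of $\sigma_j$ is
\[
\kappa_j^{1/2}\Lambda_j\kappa_j^{1/2}-\tfrac12\partial_\nu\kappa_j .
\]
Modulo operators of order $-1$, $\Lambda_j$ is the square root of the positive Laplacian of $\gamma$. So the energy form determines $\kappa_j$ and $\partial_\nu\kappa_j$ on $\gamma$, and $\Lambda_1=\Lambda_2$. Let $\Phi$ be given by (C2). The functions $\kappa_1^{1/2}$ and $\kappa_2^{1/2}\circ\Phi$ solve the same Dirichlet problem, so they are equal. Hence $\Phi^*\sigma_2=\sigma_1$.

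Let $m\ge3$. Then $\sigma_j=k_j^{-1}dV_{k_j}$ for a unique metric $k_j$. Statement (C3) concerns a single manifold, so we construct one that contains both $Y_1$ and $Y_2$.

By \cite{LU}, $k_1$ and $k_2$ have the same Taylor series along $\gamma$ in boundary normal coordinates. Hence there is a metric on $R=\gamma\times[0,1]$ that glues smoothly to either $Y_j$ along $\gamma\times\{0\}$. Take two copies $R',R''$ of $R$, and let $\gamma',\gamma''$ be the copies of $\gamma\times\{0\}$. Let $W$ be the interior connected sum of an $m$-ball $\mathbb B$ with all components of $R'$ and $R''$. Give $W$ a metric that agrees with the metric of $R$ near $\gamma'$ and $\gamma''$. Define
\[
Z_1=W\cup_{\gamma'}Y_1\cup_{\gamma''}Y_2,\qquad Z_2=W\cup_{\gamma'}Y_2\cup_{\gamma''}Y_1 .
\]
Small balls in $\mathbb B$ can be permuted by an isotopy. So $W$ has a diffeomorphism that exchanges $R'$ with $R''$ and is the identity near $\partial\mathbb B$. It induces a diffeomorphism $Z_1\to Z_2$ that is the identity near $\partial\mathbb B$.

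For boundary values supported in $\Gamma=\partial\mathbb B$, the Dirichlet energies of $Z_1$ and $Z_2$ agree. Indeed, each is obtained by minimizing, over functions on $W$, the energy in $W$ plus the common energy form of the traces on $\gamma'$ and $\gamma''$. By (C3) there is an isometry $Z_1\to Z_2$ that fixes $\partial\mathbb B$. It is the identity near $\partial\mathbb B$, and therefore on the connected set $W$. So it maps the copy of $Y_1$ attached along $\gamma'$ onto the copy of $Y_2$ attached along $\gamma'$, and it fixes $\gamma'$. \qed

\subsection{Small Caps}

\begin{lemma}\label{lem:cap}
In settings {\rm(D)} and {\rm(H)}, every $p\in N$ lies on the boundary of a regular domain.
\end{lemma}

\begin{proof}
Extend $M$ across $N$, take normal coordinates at $p$, and dilate by $1/r$. On the cylinder $\{|x'|\le1,\ |x_n|\le1\}$ the rescaled metric is Euclidean up to $O(r^2)$, and
\[
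M=\{x_n\ge r(q_0(x')+c|x'|^2)+O(r^2)\}.
\]
Here $q_0$ is a harmonic quadratic form, and $c>0$ by strict mean convexity. All errors are measured in $C^3$.

Fix a small nonzero $e\in\RR^m$. For small $r$ and $|s|\le\frac12$, the implicit function theorem gives minimal graphs over the unit ball of the form
\[
u_s=r(q_0+2c\,e\cdot x')+s+O(r^2),\qquad\partial_su_s>0 .
\]
They foliate a region containing $\{|x|\le\frac14\}$. The leaf through $p$ has $s=O(r^2)$. Its intersection $Y$ with $M$ lies over the set $\{|x'-e|^2\le|e|^2+O(r)\}$. So $Y$ is a properly embedded disc, with $p\in\partial Y$, which cuts off a disc $\Omega\subset N$. It is strictly stable because $\partial_su_s>0$.

Any minimizer for $\Omega$ has rescaled area at most $|Y|\le C|e|^m$, and its boundary lies in $\{|x|\le3|e|\}$. If $e$ was chosen small enough, the monotonicity formula confines the minimizer to $\{|x|<\frac14\}$. The maximum principle, applied to the foliation by the graphs $u_s$, then shows that it equals $Y$.
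\end{proof}

\subsection{Mean Convex Barriers}

We use the following theorem of White \cite[Theorem 2.1]{White09}. Suppose that $M$ is compact, has dimension at most seven and strictly mean convex boundary, and contains no closed embedded minimal hypersurface. Then there is a constant $C$ such that every compact hypersurface $\Sigma\subset M$, with mean curvature $H$, satisfies
\begin{equation}\label{eq:white}
|\Sigma|\le C\Big(|\partial\Sigma|+\int_\Sigma|H|\Big).
\end{equation}

\begin{lemma}\label{lem:barrier}
Let $M$ be as above, and let $K$ be a nonempty compact subset of its interior. Then there are $p\in K$ and a smooth function $\rho$ near $p$ such that $\rho(p)=0$, $d\rho(p)\ne0$, $\rho\le0$ on $K$, and $\tr_\Pi\nabla^2\rho(p)>0$ for every hyperplane $\Pi\subset T_pM$.
\end{lemma}

\begin{proof}
Choose $\kappa>0$ smaller than the minimum of the mean curvature of $N$, and so small that no closed hypersurface has $|H|\le\kappa$. This is possible by \eqref{eq:white}. Let $K_\lambda$ be the open $\lambda$-neighbourhood of $K$, with $\lambda>0$ small.

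Choose a smooth compact domain $O\subset K_\lambda$ that contains $K$ in its interior. Extend its outward unit normal to a vector field $X$ with $|X|\le1$. Choose a smooth function $h\ge\kappa$ with $h=\kappa$ outside $K_\lambda$ and $h>|\Div X|$ on $O$. Let $E\subset M$ minimize
\[
\Per(E)-\int_Eh ,
\]
where the perimeter includes any part lying on $N$. The divergence theorem gives, for almost every small $s$,
\begin{align*}
\Per(E\cup O)-\Per(E)&\le\int_{O\setminus E}\Div X,\\
\Per(E)-\Per(E\cap\{d_N>s\})&\ge\int_{E\cap\{d_N<s\}}(-\Delta d_N).
\end{align*}
Since $-\Delta d_N>\kappa$ near $N$, minimality shows that, up to null sets, $E$ contains $O$ and misses a collar of $N$. As $n\le7$, $\partial E$ is a smooth closed hypersurface with mean curvature $h$. By the choice of $\kappa$ it must meet $K_\lambda$.

So $s_0=\dist(K,\partial E)$ lies in $(0,\lambda)$. Let it be attained at $p\in K$ and $z\in\partial E$. Take a small piece of hypersurface $\Sigma$, tangent to $\partial E$ at $z$ and otherwise outside $E$. Choose it so that its principal curvatures at $z$ are those of $\partial E$ decreased by $\kappa/2m$. Then $z$ is the only point of $\Sigma$ nearest to $p$, and $p$ is not a focal point of $\Sigma$. Hence $\rho=s_0-\dist(\cdot,\Sigma)$ is smooth near $p$, vanishes at $p$, has unit gradient, and is nonpositive on $K$.

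By the Riccati equation, the level set of $\rho$ through $p$ has mean curvature at least $\kappa/2-C\lambda$, where $C$ depends only on the Ricci curvature of $M$. This is positive for small $\lambda$. So the trace inequality holds for $\Pi=\ker d\rho(p)$. Replacing $\rho$ by $\rho+\Lambda\rho^2$, with $\Lambda$ large, gives it for all $\Pi$.
\end{proof}

\end{document}
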